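# Directional transience implies Sznitman's condition (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a nearest-neighbour random walk in an i.i.d. environment on $\mathbb Z^d$, $d\ge2$. We prove that if the walk escapes in some direction with positive probability, then its backtracking distance has an exponential tail, so that Sznitman's condition (T) holds. The single-site law is only required to satisfy an expansion condition, which holds for all uniformly elliptic laws and all Dirichlet laws. Hence every directionally transient uniformly elliptic walk satisfies the quenched central limit theorem, and every Dirichlet walk with nonzero mean drift satisfies (T). For arbitrary elliptic laws, we show that escape at any polynomial rate implies the polynomial ballisticity condition of every order.

## 1. Introduction

A *row* is a probability vector on the $2d$ unit vectors of $\mathbb Z^d$ whose entries are all positive. An environment $\omega=(\omega(x,\cdot))_{x\in\mathbb Z^d}$ consists of i.i.d. rows with law $\nu$. We write $P,E$ for its law and expectation. Under $P^\omega_x$, the chain $X$ starts at $x$ and steps from $y$ to $y+e$ with probability $\omega(y,e)$. The joint law of $(\omega,X)$ is $\mathbb P_x$, and $\mathbb P=\mathbb P_0$. The law $\nu$ is *uniformly elliptic* if the entries are bounded below by a positive constant.

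Let $A_\ell=\{X_n\cdot\ell\to+\infty\}$. *Condition (T)* holds in direction $\ell$ if, for all $u$ near $\ell$ and all $b>0$, the probability of leaving $\{-bL<x\cdot u<L\}$ on the negative side decays exponentially in $L$. Condition (T′) asks for decay like $e^{-cL^\gamma}$ for every $\gamma<1$.

### Previous results

Guo's thesis [G, §1.3] reviews the basic questions about this model: the zero–one law for $A_\ell$, the law of large numbers, and the central limit theorem. For directionally transient walks, the general central limit theorems assume a ballisticity condition.

- Under uniform ellipticity, (T) or (T′) gives nonzero speed and the annealed invariance principle [S1, S2], and also the quenched one [BZ, RS].
- Polynomial decay of sufficiently high order implies (T′) [BDR], and (T′) implies (T) [GR]. Guerra [Gu] lowered the required order to anything above $d-1$.
- Laws that are not uniformly elliptic are treated in [CR, BRS, BSS], again assuming a quantitative exit estimate.

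The conjecture that directional transience alone implies (T) is called the strong form of the ballisticity conjecture [Gu].

Two recent preprints of OpenAI prove the zero–one law for all elliptic i.i.d. environments in $d\ge3$ [O1], and that directional transience implies nonzero speed under uniform ellipticity [O2]. The planar zero–one law is due to Zerner and Merkl [ZM].

For Dirichlet laws with weights $(\alpha_e)$, condition (T′) was known when $\sum_i|\alpha_{e_i}-\alpha_{-e_i}|>1$ [T], or when one weight is sufficiently small [BRS]. It was conjectured in [BRS] to hold for all nonsymmetric weights.

### New results

For a set $A$ of rows and $R>1$, let $A^R$ be the set of rows $\omega'$ for which some $\omega\in A$ satisfies $R^{-1}<\omega'(e)/\omega(e)<R$ for all $e$. Our assumption is:

> **(X)** There is $R>1$ such that $\nu(A^R)\ge2\nu(A)$ for every Borel set $A$ with $\nu(A)\le1/R$.

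Uniformly elliptic laws and Dirichlet laws satisfy (X); see Section 7.

**Theorem 1.** *Let $\nu$ satisfy (X), and suppose $\mathbb P(A_\ell)>0$ for some $\ell$. There is a unit vector $\hat v$ with $\hat v\cdot\ell>0$ such that $X_n/|X_n|\to\hat v$ almost surely. For every $u$ with $u\cdot\hat v>0$ there are $C,c>0$ such that*
$$\mathbb P\Big(\inf_n X_n\cdot u\le -L\Big)\le Ce^{-cL}\qquad(L>0).$$
*In particular, (T) holds in direction $\ell$.*

**Theorem 2.** *Let $\nu$ be any law on rows. Suppose that for some $\ell$ and $\gamma>0$, with positive probability $X_n\cdot\ell\ge n^\gamma$ for all large $n$. Then for some unit lattice vector $e$, the probability of leaving $\{|x\cdot e|<L,\ |x|<L^2\}$ at a point with $x\cdot e<L$ is $O(L^{-M})$ for every $M$.*

So the polynomial condition of [BDR, CR] is necessary for ballisticity in every elliptic i.i.d. environment.

**Corollary 3.** *If $\nu$ is uniformly elliptic and $\mathbb P(A_\ell)>0$ for some $\ell$, the walk has a deterministic nonzero velocity and satisfies the annealed and quenched invariance principles with nondegenerate covariance.*

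**Corollary 4.** *Let $\nu$ be Dirichlet with weights $(\alpha_e)$, and let $\kappa=2\sum_e\alpha_e-\max_e(\alpha_e+\alpha_{-e})$. Then (T) holds in some direction if and only if $\sum_e\alpha_ee\ne0$. In that case the velocity is nonzero if and only if $\kappa>1$, and both invariance principles hold if $\kappa>2$.*

The velocity criterion in Corollary 4 was known for $d\ge3$ [Sa] and is new for $d=2$.

### Relation to [O1, O2] and method

Condition (T) is not among the main results stated in [O2]. For uniformly elliptic laws, however, it can also be extracted from that paper: its crossing estimate (5) and a union bound give the polynomial condition. That route requires uniform ellipticity. We use neither this estimate nor the main theorems of [O1, O2], and we obtain a short new proof of the theorem of [O2].

The main new argument is in Section 4. We zoom in on a backtracking path and find a time at which it sees too many independent rare events.

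Several auxiliary ideas come from earlier work. Stopping one path at its first contact with another goes back to [ZM], and combining this with posterior martingales is due to [O1]. Lemma 8 refines that device so that the loss is much smaller than logarithmic. Proposition 5 and Lemma 11 adapt arguments of [O2] to laws that are not uniformly elliptic. The ratio used in Lemma 14 is modelled on Sznitman's effective criterion [S2].

## 2. Preliminaries

Constants $C,c$ may change from line to line. The hitting time of a set $G$, with time zero included, is $T_G$.

**Fresh rows.** At a stopping time, given the path so far, the rows at sites from which the walk has not yet stepped are i.i.d. with law $\nu$.

**First contact.** For a finite path $\chi$, let $\chi^\circ$ be the set of sites from which it steps. Let $\omega(\chi)$ be the product of its transition probabilities, and put $w(\chi)=E\,\omega(\chi)$ and $\sigma_\chi=T_{\chi^\circ}$. If $\phi_t\ge0$ is a function of $(X_0,\dots,X_t)$, then
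$$w(\chi)\,\mathbb E[\phi_{\sigma_\chi};\sigma_\chi<\infty]=\mathbb E[\omega(\chi)\phi_{\sigma_\chi};\sigma_\chi<\infty].\tag{1}$$
Indeed, a path stopped at $\sigma_\chi$ uses no row in $\chi^\circ$. The identity remains true when some rows outside $\chi^\circ$ are frozen.

**Regeneration.** We use the following standard facts; see [SZ, ZM], or [O1, §2] for this exact form. Suppose $\mathbb P(A_\ell)>0$. Then $D=\{X_n\cdot\ell\ge0\ \forall n\}$ has positive probability. Put $\hat{\mathbb P}=\mathbb P(\cdot\mid D)$. Call $n\ge1$ a regeneration time if $X_i\cdot\ell<X_n\cdot\ell\le X_j\cdot\ell$ whenever $i<n\le j$.

Under $\hat{\mathbb P}$, these times cut the path into infinitely many i.i.d. pieces, and the gain in $X\cdot\ell$ over a piece has finite mean. Under $\mathbb P$, a first regeneration time $\tau_1$ exists almost surely on $\{\sup_nX_n\cdot\ell=\infty\}$. Given the path up to $\tau_1$, the translated remainder has law $\hat{\mathbb P}$.

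**Proposition 5.** *If $\mathbb P(A_\ell)>0$, there is a unit vector $\hat v$ with $\hat v\cdot\ell>0$ such that $X_n/|X_n|\to\hat v$ almost surely on $A_\ell$.*

*Proof.* Normalize $\|\ell\|_\infty=1$ and choose a lattice step $e$ with $e\cdot\ell=1$. Group consecutive pieces so that each group gains $H_i\ge1$ in direction $\ell$. By Wald's identity, $\hat{\mathbb E}H<\infty$. Let $W_i$ be the largest distance of the $i$th group from its starting point. By the strong law, it suffices to prove $\hat{\mathbb E}W<\infty$.

Suppose not. Then $m(s)=\hat{\mathbb E}[W\wedge s]$ is concave, unbounded and $o(s)$. Fix an integer $b\ge4\hat{\mathbb E}H$ and put $\eta=1/(16(b+1))$. For large $a$, let $N$ be the least integer with $m(aN)\ge\eta a$. Then $m(aN)\le2\eta a$. Put $n=(b+1)N$ and
$$\mathcal R_i=\Big\{\sum_{j\le k}W_j\le ak\ \text{ and }\ \sum_{j\le k}H_j\le bk\ \text{ for all }k\le i\Big\}.$$
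The maximal ergodic inequality, applied to $H_j$ and to $W_j\wedge2an$, gives $\hat{\mathbb P}(\mathcal R_n^c)\le\frac14+m(2an)/a\le\frac12$.

A step $e$ followed by a path in $D\cap\mathcal R_n$ stays in $\mathcal K=\{z:|z|\le2a\,z\cdot\ell\}$ until $X\cdot\ell$ exceeds $n$. So the walk stays in $\mathcal K$ that long with probability at least $c_0=\frac12E[\omega(0,e)]\,\mathbb P(D)$, which does not depend on $a$.

For a unit lattice vector $u$, put
$$Y(x)=u\cdot x+2a\,x\cdot\ell,\qquad Q_t=\frac{Y(X_t)}{a(1+\max_{s\le t}X_s\cdot\ell)}.$$
Let $Q^u$ be the supremum of $Q_t$ before the walk leaves the strip $\{0\le x\cdot\ell\le n\}$. When $Q_t$ first exceeds $y>0$, it is at most $y+3$, and $Y(X_t)$ is a strict record. Since $0\le Y(z)\le4a\,z\cdot\ell$ on $\mathcal K$, the cone $X_t+\mathcal K$ is fresh. With conditional probability at least $c_0$, the walk leaves the strip within this cone, and meanwhile $Q$ stays at most $y+7$. Hence
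$$\mathbb P(Q^u>y)\le Ce^{-cy}\quad\text{uniformly in }a.\tag{2}$$

Now fix $B>1$. The events $\mathcal R_{i-1}\cap\{W_i>Bai,\ H_i\le i\}$, $1\le i\le N$, are disjoint. Their union has $\hat{\mathbb P}$-probability at least
$$\frac12\Big(\frac{m(BaN)-m(Ba)}{Ba}-\sum_{i\ge1}\hat{\mathbb P}(W>Bai,\ H>i)\Big)\ge\frac{\eta}{2B}-o(1)$$
as $a\to\infty$, by dominated convergence. On the $i$th event, the walk reaches distance $(B-1)ai$ while $0\le X\cdot\ell\le(b+1)i$. So $Q^u\ge(B-1)/(\sqrt d(b+2))$ for some $u$. For large $B$ this contradicts (2). ∎

In the rest of Sections 2–6 we assume $\mathbb P(A_\ell)>0$. After a lattice symmetry, $\hat v\cdot e_1>0$. Call $h(x)=x\cdot e_1$ the *level* of $x$, and let $T_m$ be the hitting time of level $m$. Put
$$M=2/(\hat v\cdot e_1),\qquad \mathcal C=\{z:|z|\le Mh(z)\},\qquad q(x)=P_x^\omega(X_t\in x+\mathcal C\ \forall t),\qquad p=E\,q(0).$$
For some $k$, the walk stays in $\mathcal C-ke_1$ with positive probability. Prefixing $k$ steps $e_1$ shows that $p>0$. By ellipticity, a walk that stays in $\mathcal C$ almost surely reaches every positive level.

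Let $\delta_0=1/(4M)$ and $\mathcal U=\{u:u\cdot e_1=1,\ |u-e_1|\le\delta_0\}$.

**Lemma 6.** *For $u\in\mathcal U$ and $n\ge1$, the probability that the walk reaches distance $R$ from the origin without leaving $\{|x\cdot u|\le n\}$ is at most $Ce^{-cR/n}$.*

*Proof.* Let $u'=u+\delta_0e$, where $e$ is a unit lattice vector. On $\mathcal C$, both $z\cdot u$ and $z\cdot u'$ are at least $|z|/(2M)$. When $X\cdot u'$ first exceeds $y\ge0$, the cone at the current position is fresh, and with probability $p$ the walk stays in it. It then leaves the slab before $X\cdot u'$ exceeds $y+10Mn$. So the supremum of $X\cdot u'$ before exit has a geometric tail on scale $n$. Finally, if $|x|\ge R$ and $|x\cdot u|\le n$, then $x\cdot u'\ge\delta_0R/\sqrt d-n$ for some $e$. ∎

In particular, the walk almost surely leaves every such slab.

## 3. A switching inequality

The annealed walk is not Markov. This section proves a substitute: if the walk is likely to visit a site from which a fresh walk could reach a set $G$, then it has a fair chance of reaching $G$ itself.

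**Lemma 7.** *Let $(M_t(i))_{t\ge0}$ be countably many martingales for one filtration, with values in $[0,b]$ and $\sum_iM_t(i)\le1$. For $0<a\le b$, the sum $Z=\sum_i(\sup_tM_t(i)-a)_+$ satisfies $\|Z\|_2\le\sqrt2\log(b/a)$.*

*Proof.* We use Garsia's argument. Define $Z_t$ with suprema up to time $t$, and put $Z_{-1}=0$. Doob's inequality gives
$$\mathbb E[Z-Z_{t-1}\mid\mathcal F_t]\le\sum_i\int_a^b\frac{M_t(i)}{y}\,dy\le\log(b/a).$$
Now take expectations in $Z^2\le2\sum_t(Z_t-Z_{t-1})(Z-Z_{t-1})$. ∎

An *$r$-bridge* from $x$ is a path in $x+\mathcal C$ that starts at $x$ and ends at its first visit to level $h(x)+r$. Let $\mu_r(z)$ be the total weight $w$ of the $r$-bridges from $0$ to $z$. For $r\ge1$, the measure $\mu_r$ has mass in $[p,1]$ and at most $Cr^{d-1}$ atoms.

Choose a smallest set $\mathsf T_r$ with $\mu_r(\mathsf T_r)\ge p/2$. Obtain $\mathsf S_r$ by deleting the $|\mathsf T_r|-1$ heaviest atoms from the support of $\mu_r$. Then $\mu_r(\mathsf S_r)\ge p/2$, and every atom in $\mathsf S_r$ has mass at most $1/|\mathsf T_r|$. Put
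$$V(r)=\max_{1\le r'\le r}|\mathsf T_{r'}|.$$
This function is nondecreasing, and $1\le V(r)\le Cr^{d-1}$.

Fix positive integers with $3k\le n\le K$. Choose $r_1\in[1,k]$ with $|\mathsf T_{r_1}|=V(k)$, and put $r=n-k-r_1$. For a site $x$ with level in $(-n,-n+k]$, a *route* from $x$ is a concatenation of:

1. a bridge, possibly trivial, to level $-n+k$;
2. an $r_1$-bridge with displacement in $\mathsf S_{r_1}$, ending at level $-r$;
3. an $r$-bridge with displacement in $\mathsf T_r$, ending at level $0$.

Let $\rho_x(G)$ be the total weight $w$ of the routes from $x$ that end in $G$. The three parts use disjoint levels, so their weights multiply. The total mass of $\rho_x$ therefore lies in $[p^3/4,1]$.

**Lemma 8.** *Freeze the rows at levels $\ge0$, let the other rows be i.i.d., and start the walk on level $0$. Let $G$ be a subset of level $0$. Let $O$ be a nonempty finite set of sites with levels in $(-n,-n+k]$, such that $\rho_x(G)\ge\varepsilon$ for all $x\in O$. Put*
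$$S=T_G\wedge T_{-n},\qquad\eta=\mathbb P(T_G<T_{-n}),\qquad\eta'=\mathbb P(T_{-n+2k}<T_G<T_{-n}).$$
*Then for $0<\delta<1$,*
$$\varepsilon\,\mathbb P(T_O<S)\le(2+2\log|O|)\big(\sqrt{\eta'}+\delta\big)+\eta\log\frac1\delta+2\sqrt\eta\,\log\frac{V(K)}{V(k)}.$$

*Proof.* For $x\in O$, define the martingale
$$\pi_t(x)=\mathbb P(T_O<S,\ X_{T_O}=x\mid X_0,\dots,X_t).$$
Write a route as $\chi=\chi'\chi''$, where $\chi''$ is its third part. For $y$ on level $-r$, let $\varkappa(x,y)$ be the total weight of the possible $\chi'$ from $x$ to $y$. Then $\varkappa(x,y)\le1/V(k)$ and $\sum_y\varkappa(x,y)\le1$. Put $\tilde\pi_t(y)=\sum_x\pi_t(x)\varkappa(x,y)$.

Write $\pi^*,\tilde\pi^*$ for the suprema over time, and set
$$a=1/V(K),\qquad\Pi=\sum_x\pi^*(x),\qquad\Pi'=\sum_y(\tilde\pi^*(y)-a)_+.$$
Then $\sum_y\tilde\pi^*(y)\le\Pi$. Lemma 7, with thresholds $1/|O|$ and $a$, gives
$$\|\Pi\|_2\le1+\sqrt2\log|O|,\qquad\|\Pi'\|_2\le\sqrt2\log\frac{V(K)}{V(k)}.\tag{3}$$

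For $z$ in the slab $\{-n<h<0\}$, let $f(z)$ be the $P^\omega_z$-probability of leaving the slab at a point of $G$. Define $f_y(z)$ in the same way with $G\cap(y+\mathsf T_r)$ in place of $G$. Set both functions to zero outside the slab. Put
$$F=\sup_{t<S}f(X_t),\qquad F'=\sup_{t<S}f(X_t)1_{\{h(X_t)<-r\}},\qquad F_y=\sup_{t<S}f_y(X_t).$$
Apply the quenched Markov property at the first time each quantity exceeds $s$. Since $-r\le-n+2k$, we get
$$\mathbb P(F>s)\le\eta/s,\qquad\mathbb P(F'>s)\le\eta'/s,\qquad\mathbb P(F_y>s)\le\eta_y/s,$$
where $\eta_y=\mathbb P(T_G<T_{-n},\ X_{T_G}\in y+\mathsf T_r)$. Also $\sum_y\eta_y\le V(K)\eta$. Integrating gives
$$\|F\|_2\le\sqrt{2\eta},\qquad\|F'\|_2\le\sqrt{2\eta'},\qquad a\sum_y\mathbb E(F_y-\delta)_+\le\eta\log\frac1\delta.\tag{4}$$

By the hypothesis on $O$,
$$\varepsilon\,\mathbb P(T_O<S)\le\sum_{x\in O}\ \sum_{\chi:\,x\to G}w(\chi)\,\mathbb P(T_O<S,\ X_{T_O}=x).$$
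Split each event according to whether $\sigma_{\chi''}<S$.

*The part with $\sigma_{\chi''}\ge S$.* Since $x\in\chi^\circ$, we have $\sigma_\chi<S$, and this first contact is below level $-r$. Conditioning at $\sigma_\chi$ and using (1), this part is at most
$$\sum_x\sum_\chi\mathbb E\big[\omega(\chi)\pi_{\sigma_\chi}(x);\ \sigma_\chi<S,\ h(X_{\sigma_\chi})<-r\big].$$
The routes from $x$ are distinct paths stopped on leaving the slab. By the Markov property, those that meet a given set and end in $G$ have total $\omega$-weight at most the supremum of $f$ on that set. So this part is at most $\mathbb E[\Pi F']$.

*The part with $\sigma_{\chi''}<S$.* Sum first over $x$ and $\chi'$, condition at $\sigma_{\chi''}$, and use (1). The same argument bounds this part by
$$\sum_y\ \sum_{\chi'':\,y\to G}\mathbb E\big[\omega(\chi'')\tilde\pi_{\sigma_{\chi''}}(y);\ \sigma_{\chi''}<S\big]\le\mathbb E\sum_y\tilde\pi^*(y)F_y.$$
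Since $F_y\le F$,
$$\tilde\pi^*(y)F_y\le\delta\,\tilde\pi^*(y)+a(F_y-\delta)_++(\tilde\pi^*(y)-a)_+F.$$
Sum over $y$, and apply Cauchy–Schwarz, (3) and (4) to both parts. ∎

## 4. Fast backtracking is rare

This section does not use (X).

**Proposition 9.** *For every $A\ge1$ and all large $N$, we have $\mathbb P(T_{-N}\le N^A)\le N^{-A}$.*

We define three kinds of rare event. With high probability, the walk sees few of them from any time $t\le N^A$. We then show that every descent to level $-N$ contains a time from which it sees many.

Replacing $A$ by $2A$, we may assume that $N$ is a power of two. Constants may depend on $A$. Let $B=\{|x|\le N^A\}$ and $\lambda=\log\log N$. Choose powers of two $J,\Gamma,\Lambda$ with
$$\lambda^2\le J<2\lambda^2,\qquad\log^4N\le\Gamma<2\log^4N,\qquad\Lambda=J^6.$$
A *dyadic interval* is a set of levels $(a,b]$ obtained from $(-N,0]$ by repeated halving. A *rise of $s$* is a pair of times $t<t'$ with $h(X_{t'})\ge h(X_t)+s$.

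### 4.1 Ladders

In this subsection, measure levels from the starting point. Call $a\ge1$ a *turning height* if the path visits level $a-1$, and later level $-1$, before visiting level $a$. A *ladder of length $i$* is a sequence of turning heights $a_1,\dots,a_i$ with $a_{j+1}>2a_j$. We claim that
$$\mathbb P_x(\text{there is a ladder of length }i)\le p^{-i}/i!.\tag{5}$$

Put $r_0=0$. *Attempt* $j$ begins at the first visit to level $r_j$, and fails if the walk later visits level $r_j-1$. On failure, let $r_{j+1}$ be one more than the highest level reached so far. Every turning height $a$ is some $r_j$, because the last attempt that begins below level $a$ fails before level $a$ is reached.

Each attempt uses a fresh half-space. So, if it begins, its increment $r_{j+1}-r_j$ has a fixed defective law $\varphi$ given the past. The mass of $\varphi$ is at most $1-p$. Thus $U=\sum_{j\ge1}\varphi^{*j}$ has mass at most $1/p$. The probability that $a_1<\dots<a_i$ are all turning heights is at most $\prod_jU(a_j-a_{j-1})$, where $a_0=0$. In a ladder these differences increase strictly. Summing over increasing sequences gives (5).

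### 4.2 Sealed sites

A *block* is a dyadic interval $Q=(m-K,m]$ with $K\ge N^{1/4}$. Put
$$s=K/(2J),\qquad k=K/\Gamma,\qquad m_j=m-js\quad(1\le j\le J),$$
$$G_j=\{z:\ h(z)=m_j,\ \ P^\omega_z(T_{m_j+s}<T_{m_j-1})\ge p/2\}.$$
The set $G_j$ depends only on the rows at levels in $[m_j,m_j+s)$. It contains each site of level $m_j$ with probability at least $p/2$.

The *windows* of $Q$ are the $\Gamma/4$ dyadic intervals of length $k$ in its lowest quarter. For $x$ with level in a window $(a,a+k]$, let $\rho_{x,j}$ be the measure of Section 3, with $m_j$ in the role of level $0$ and $n=m_j-a$. Put $\varepsilon=p^4/16$. Call $x$ *$j$-open* if $\rho_{x,j}(G_j)\ge\varepsilon$. Call it *sealed in $Q$* if it is $j$-open for no $j$.

We have $\rho_{x,j}(G_j)\le1$ and $E\rho_{x,j}(G_j)\ge2\varepsilon$. So $x$ is $j$-open with probability at least $\varepsilon$, independently over $j$. Distinct blocks containing $h(x)$ in their lowest quarter use disjoint sets of rows. There are at most $2N$ collections of such blocks, so
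$$P(x\text{ is sealed in at least }i\text{ blocks})\le2Ne^{-\varepsilon Ji}.\tag{6}$$

### 4.3 Lucky intervals

Call a block length $K$ *tame* if $\log(V(K)/V(K/\Gamma))\le J$. By telescoping, the number of block lengths that are not tame is at most
$$\frac{\log_2\Gamma\cdot\log V(N)}{J}\le\frac{C\log N}{\lambda}.\tag{7}$$

For a path starting above $Q=(m-K,m]$, let $\mathcal B_Q$ be the event that both of the following hold:

- $T_{m-K}<\infty$, and there is no rise of $s$ during $[T_m,T_{m-K}]$;
- for every window $(a,a+k]$, the path visits before $T_a$ a site of $B$ in that window which is not sealed in $Q$.

Let $\mathcal G_m$ be generated by the rows at levels $\ge m$ and the path stopped at $T_m$. Given $\mathcal G_m$, the lower rows are i.i.d. Also $\mathcal B_Q\in\mathcal G_{m-K}$.

**Lemma 10.** *If $N$ is large, $K$ is tame and $h(x)>m$, then $\mathbb P_x(\mathcal B_Q\mid\mathcal G_m)\le1-J^{-5}$.*

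*Proof.* Condition on $\mathcal G_m$, with $T_m<\infty$. Let $\vartheta$ be the probability of a rise of $s$ between $T_m$ and $T_{m-K}$. If $\vartheta\ge J^{-5}$ we are done, so assume $\vartheta<J^{-5}$. By the definition of $G_j$, the event $\{T_{G_j}<T_{m-K}\}$ has probability at most $2\vartheta/p$.

Fix a window $(a,a+k]$, and let $O_j$ be the set of its $j$-open sites in $B$. Then
$$\mathcal B_Q\subset\bigcup_{j\le J}\Big(\{T_{G_j}<T_{m-K}\}\cup\{T_{O_j}<T_{G_j}\wedge T_a\}\Big).$$
The sets $G_j$ and $O_j$ are $\mathcal G_{m_j}$-measurable. When $O_j$ is nonempty, apply Lemma 8 conditionally on $\mathcal G_{m_j}$, with $\delta=\Gamma^{-1/2}$.

Here $\log|O_j|\le C\log N$, and the mean of $\eta$ is at most $2\vartheta/p$. For fixed $j$, the values of $\eta'$ sum to at most $2$ over the windows, because each time lies in at most two of the intervals $(T_{a+2k},T_a)$. Average over the windows and take expectations. By Jensen's inequality, the probability of $\mathcal B_Q$ is at most
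$$CJ\big(\Gamma^{-1/2}\log N+\vartheta\log\Gamma+\sqrt\vartheta\,J\big)\le CJ^{-1/2}\le\tfrac12.\qquad∎$$

Let $I$ be a dyadic interval of length $\Lambda K$, where $K$ is a tame block length. For a path starting in the upper half of $I$, call $I$ *lucky* if $\mathcal B_Q$ occurs for all $\Lambda/2$ blocks $Q$ of length $K$ in its lower half.

Distinct dyadic intervals containing $h(x)$ in their upper half have disjoint lower halves. Applying Lemma 10 to their blocks from top to bottom gives
$$\mathbb P_x(\text{at least }i\text{ intervals are lucky})\le2Ne^{-Ji/2}.\tag{8}$$

### 4.4 Proof of Proposition 9

Put $i_0=\lceil C_0\log N/\lambda\rceil$ and $i_1=\lceil C_0\log N/J\rceil$. Note that $\log(i_0!)\sim C_0\log N$. If $C_0$ is large, then (5) with $i=i_0$, and (6) and (8) with $i=i_1$, are each at most $N^{-(d+3)A}$.

For $t\le N^A$ and any event $\mathcal E$, the quenched Markov property gives
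$$\mathbb P\big((\omega,X_{t+\cdot})\in\mathcal E\big)\le\sum_{x\in B}\mathbb P_x(\mathcal E).$$
So, with probability at least $1-N^{-A}$, the following holds.

> **(∗)** For every $t\le N^A$, the path $X_{t+\cdot}$ has no ladder of length $i_0$ and fewer than $i_1$ lucky intervals, and $X_t$ is sealed in fewer than $i_1$ blocks.

We show that (∗) is incompatible with $T_{-N}\le N^A$.

A *descent* of $I=(a,b]$ is a time interval $[t_0,t_1)$ during which the level stays in $I$, with $h(X_{t_0})=b$ and $h(X_{t_1})=a$. It contains a *first descent* of each $(a',b']\subset I$. That descent ends at the first visit to level $a'$ after $t_0$, and begins at the last preceding visit to level $b'$.

If $T_{-N}\le N^A$, begin with the descent of $(-N,0]$ that ends at $T_{-N}$. While the current interval $I$ has length at least $\sqrt N$, put $K=|I|/\Lambda$ and $s=K/(2J)$. Pass to the first descent of the subinterval given by the first applicable rule below. Each rule secures a property for every time $t$ in the new descent, so later steps preserve that property.

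**Rule 0: $K$ is not tame.** Take the upper half of $I$.

**Rule 1: there is a rise of $s$ at times $u<u'$ in $[t_0,t_1]$.** Take the dyadic interval $(a',a'+s/8]$ with $h(X_u)\le a'<h(X_u)+s/8$. Its first descent ends by time $u$. From any time $t$ in it, the path climbs more than $3s/4$ and then falls below $h(X_t)$, without going above $I$. So $X_{t+\cdot}$ has a turning height in $(3s/4,|I|]$. Later uses of this rule give turning heights at most $s/8$, so all these heights form a ladder.

**Rule 2: for the path $X_{t_0+\cdot}$, the event $\mathcal B_Q$ occurs for every block of length $K$ in the lower half of $I$.** Take the upper half. From any time $t$ in its first descent, the first passages through the lower half are the same as from $t_0$. So $I$ is lucky for $X_{t+\cdot}$.

**Rule 3: otherwise.** Some such block $Q$ is crossed without a rise of $s$, yet $\mathcal B_Q$ fails. Hence $Q$ has a window $(a',a'+k]$ in which every site that $X_{t_0+\cdot}$ visits before reaching level $a'$ is sealed in $Q$. Take this window. Then $X_t$ is sealed in $Q$ throughout the new descent.

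Let $n_j$ be the number of uses of Rule $j$. Apply (∗) at a time in the final descent. This gives $n_1<i_0$ and $n_2,n_3<i_1$, while (7) bounds $n_0$. The interval length has fallen from $N$ to below $\sqrt N$, so
$$\tfrac12\log_2N\le n_0+n_1\log_2(16J\Lambda)+n_2+n_3\log_2(\Lambda\Gamma)\le C\,\frac{\log\lambda}{\lambda}\,\log N.$$
This is false for large $N$. ∎

## 5. Removing the time restriction

Let $g_n(x)$ be the $P_x^\omega$-probability of moving farther than $2n^2$ from $x$ before returning to $x$. Put $\Theta(n,t)=E(1-g_n(0))^t$. We verify the following absence of deep traps under the hypothesis of either theorem.

> **(NT)** For every $A$ there is an integer $A'$ such that $\Theta(n,n^{A'})\le n^{-A}$ for all large $n$.

**Lemma 11.** *Under (X), there is $\theta\in(0,1)$ with $E\,q(0)^{-\theta}<\infty$, and (NT) holds.*

*Proof.* Let $R$ be as in (X), and put $\alpha=\log2/(2\log R)$. Iterating (X) on the sets $\{\omega(e_1)<t\}$ gives $P(\omega(0,e_1)<t)\le Ct^\alpha$.

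Let $\mu$ be a finitely supported probability measure on one level, and write $\mu(q)=\sum_x\mu(x)q(x)$. List the sites $z_1,z_2,\dots$ of $\operatorname{supp}\mu+\mathcal C$ level by level. Put $Z_i=\{z_1,\dots,z_i\}$ and
$$a_i=\sum_x\mu(x)\,P_x^\omega(\text{the walk stays in }x+\mathcal C\text{ up to and including its exit from }Z_i).$$
Then $a_0=1$, $a_i\downarrow\mu(q)$, and $a_i$ depends only on the rows in $Z_i$. Moreover:

(a) $a_i\ge\omega(z_i,e_1)\,a_{i-1}$, since a walk arriving at $z_i$ may step upward.

(b) If each entry of the row at $z_i$ changes by a factor at most $R$, then $a_i$ changes by a factor at most $R^2$. Indeed, decomposing into excursions from $z_i$ writes each summand as
$$c_1+c_2\,\frac{\sum_e\omega(z_i,e)u_e}{\sum_e\omega(z_i,e)v_e},$$
with nonnegative coefficients that do not depend on that row.

Let $\iota$ be the first $i$ with $a_i<p/2$. Since $E\mu(q)=p$, we have $P(\iota<\infty)\le1-p/2$.

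We next bound the overshoot at $\iota$. Condition on the rows in $Z_{i-1}$, with $\iota\ge i$, and let $F(t)$ be the probability that $a_i<t$. By (a), there is a constant $t_0\le p/2$ with $F(t_0)\le1/R$. By (b) and (X), $F(t)\ge2F(t/R^2)$ for $t\le t_0$. Hence $F(t)\le Ct^\alpha F(p/2)$ for $t\le p/2$. Summing over $i$ gives
$$P(\iota<\infty,\ a_\iota<t)\le Ct^\alpha.$$

On $\{\iota<\infty\}$, the surviving mass $a_\iota$ sits at unrevealed sites on levels $n=h(z_\iota)$ and $n+1$. Require the mass on level $n$ to take one step upward. This produces a measure $\xi\mu'$ on level $n+1$, where $\mu'$ is a finitely supported probability measure. It is determined by the rows up to level $n$. Since $\mathcal C+\mathcal C\subset\mathcal C$, we have $\mu(q)\ge\xi\,\mu'(q)$.

By Jensen's inequality and the two tail bounds, $E[\xi^{-\alpha/2};\iota<\infty]\le C$, uniformly in $\mu$. By Hölder's inequality, for sufficiently small $\theta<\min(1,\alpha/2)$,
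$$E[\xi^{-\theta};\iota<\infty]\le1-p/4.$$
Start from $\mu=\delta_0$, and restart from $\mu'$ in the fresh upper half-space whenever $\iota<\infty$. Almost surely there are finitely many restarts, and
$$E\,q(0)^{-\theta}\le(2/p)^\theta\sum_{j\ge0}(1-p/4)^j<\infty.$$

Finally, $g_n(0)\ge\omega(0,e_1)q(e_1)$, and these two factors are independent. Since $(1-g)^t\le(tg)^{-\theta}$, we get $\Theta(n,t)\le Ct^{-\theta}$. ∎

**Lemma 12.** *Under the hypothesis of Theorem 2, (NT) holds.*

*Proof.* By Proposition 5, $\liminf_m\mathbb P(T_m\le m^{2/\gamma})>0$. Fix an integer $A$. Suppose that $\Theta(n,t)>n^{-A}$ for infinitely many $n$, where $t=n^{A'}$ and $A'$ will be chosen below.

Put $R=2n^2$, and let $S$ be the exit time from $\{0\le h\le2R+1\}$. Since $p>0$, some site $x$ on level $R+1$ has $\mathbb P(T_{\{x\}}<S)\ge cR^{-d}$. Put
$$g=g_n(x),\qquad f(z)=P^\omega_z(T_{\{x\}}<S),\qquad F=\sup_{s<S}f(X_s).$$
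As in (4), the $P_0^\omega$-mean of $F^2$ is at most $2f(0)$.

Let $\chi$ range over the paths that start at $x$, stay within distance $R$ of $x$, and end at their $t$th return to $x$. Their total $\omega$-weight is $(1-g)^t$. Those that meet a given set have total $\omega$-weight at most the supremum of $f$ on that set. So (1) gives
$$cR^{-d}\Theta(n,t)\le\sum_\chi w(\chi)\,\mathbb P(\sigma_\chi<S)\le\mathbb E\min\{(1-g)^t,F\}\le e^{-\sqrt t}+\big(2E[f(0);\,g\le t^{-1/2}]\big)^{1/2}.$$
If $g\le t^{-1/2}$, a walk at $x$ makes $\lfloor\sqrt t/2\rfloor$ returns within the slab with probability at least $1/2$. Hence $\mathbb P(S\ge\sqrt t/2)\ge cn^{-4d-2A}$.

A fresh trial of this event begins at the first visit to each level in $(2R+2)\mathbb N$. With $m=(2R+2)n^{4d+2A+1}$, it follows that $\mathbb P(T_m<\sqrt t/2)\le e^{-cn}$. If $A'$ is so large that $\sqrt t/2>m^{2/\gamma}$, this is a contradiction. ∎

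**Proposition 13.** *Under (NT), the probability of leaving $\{|h(x)|<n,\ |x|<n^2\}$ below level $n$ decays faster than every power of $n$.*

*Proof.* Let $t=n^{A'}$. On this event, one of three things happens:

- The walk reaches distance $n^2$ within $\{|h|\le n\}$. By Lemma 6, this has probability at most $Ce^{-cn}$.
- It returns $t$ times to some site before leaving the ball $\{|x|<n^2\}$. This has probability at most $Cn^{2d}\Theta(n,t)$.
- $T_{-n}\le Cn^{2d}t$. By Proposition 9, this probability decays faster than every power.

Choose $A'$ according to (NT). ∎

Lemma 12 and Proposition 13 prove Theorem 2.

## 6. Exponential decay

Assume (X). For $u\in\mathcal U$, a step changes $x\cdot u$ by at most $1$. The *top layer* and *bottom layer* of a slab $\{a\le x\cdot u<b\}$ are $\{b-1\le x\cdot u<b\}$ and $\{a\le x\cdot u<a+1\}$.

**Lemma 14.** *Let $u\in\mathcal U$. Suppose that the probability of leaving $\{|x\cdot u|<n\}$ on the negative side decays faster than every power. Then for integers $m\ge1$ and $n\ge0$, the probability of leaving $\{-n\le x\cdot u<m\}$ at the bottom, after visiting its top layer, is at most $Ce^{-c(m+n)}$. Consequently,*
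$$\mathbb P\Big(\inf_tX_t\cdot u<-n\Big)\le Ce^{-cn}.$$

*Proof.* For a slab $S$, let $r_S(x)$ and $q_S(x)=1-r_S(x)$ be the $P^\omega_x$-probabilities of leaving at the bottom and at the top. Then $q_S\ge q$. Put $\beta=\theta/4$ and, for real $n\ge4$,
$$\psi(n)=\sup E\big[(r_S(x)/q_S(y))^\beta\big].$$
The supremum is over slabs $S$ of width $n$, sites $x$ in the top layer, and sites $y$ in the bottom layer. By Cauchy–Schwarz, Lemma 11 and the hypothesis, $\psi$ decays faster than every power.

Split a slab $S$ of width $2n$ into its upper half $S_1$ and lower half $S_2$. Take $x,y$ as above, and let $\mathcal D$ be the set of sites within distance $n^3$ of $x$ or $y$. Let $\hat r_i$ be the maximum of $r_{S_i}$ over the top layer of $S_i$ within $\mathcal D$. Let $\hat q_i$ be the minimum of $q_{S_i}$ over its bottom layer within $\mathcal D$.

Kill the walk if it visits $S\setminus\mathcal D$ before leaving $S$. Let $\epsilon_x,\epsilon_y$ be the quenched killing probabilities from $x$ and $y$. By Lemma 6, their means are at most $Ce^{-cn^2}$.

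Let $g_1$ be the largest probability that the killed walk leaves $S$ at the bottom, starting in the bottom layer of $S_1$. Define $g_2$ in the same way for the top layer of $S_2$. Then
$$g_1\le(1-\hat q_1)g_2,\qquad g_2\le\hat r_2+(1-\hat r_2)g_1.$$
With $\Delta=\hat r_2+\hat q_1-\hat r_2\hat q_1$, these give $g_2\le\hat r_2/\Delta$ and $1-g_1\ge\hat q_1/\Delta$. Therefore
$$r_S(x)\le\frac{\hat r_1\hat r_2}{\Delta}+\epsilon_x,\qquad q_S(y)\ge\frac{\hat q_1\hat q_2}{\Delta}-\epsilon_y.$$
Treating the cases $\epsilon_y\le q_S(y)$ and $\epsilon_y>q_S(y)$ separately, we obtain
$$\frac{r_S(x)}{q_S(y)}\le2\,\frac{\hat r_1}{\hat q_1}\,\frac{\hat r_2}{\hat q_2}+\frac{\epsilon_x+\epsilon_y}{q(y)^2}.$$
The ratios $\hat r_i/\hat q_i$ are independent, and each has $\beta$th moment at most $|\mathcal D|^2\psi(n)$. Cauchy–Schwarz and Lemma 11 control the last term. Thus
$$\psi(2n)\le C_1n^{12d}\psi(n)^2+Ce^{-cn^2}.$$

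Put $\Psi(n)=2^{12d}C_1n^{12d}\psi(n)+2e^{-n}$. For all sufficiently large real $n$, we have $\Psi(2n)\le\Psi(n)^2$ and $\Psi(n)\le1/e$. Hence $\psi(n)\le Ce^{-cn}$.

Finally, consider the slab $S$ in the statement, of width $L=m+n$. For $x$ in its top layer, $E\,r_S(x)\le\psi(L)$. Sum over the possible first entrance points into that layer within distance $L^2$ of the origin, and use Lemma 6 for the others. This proves the first assertion. Summing over $m$ proves the second. ∎

**Proof of Theorem 1.** By Lemma 11 and Proposition 13, Lemma 14 applies with $u=e_1$. So the level is almost surely bounded below. Since the walk leaves every slab, its level is unbounded above.

Let $\tau_k$ be the regeneration times in direction $e_1$, with $\tau_0=0$. Let $W_k$ be the largest distance of the $k$th piece from its starting point. Lemma 14 with $n=0$ shows that the defective law $\varphi$ of Section 4.1 has an exponential tail. Run attempts from time $T_1$. The first successful attempt begins at a regeneration time, so $h(X_{\tau_1})$ has an exponential tail. With Lemma 6,
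$$\mathbb P(W_1\ge R)\le\mathbb P\big(h(X_{\tau_1})>\sqrt R\big)+\mathbb P\big(\inf_th(X_t)<-\sqrt R\big)+Ce^{-c\sqrt R}\le Ce^{-c\sqrt R}.$$
The same bound holds for the later pieces, because $\hat{\mathbb P}\le\mathbb P/p$. By the strong law, $X_n/|X_n|$ converges almost surely to the direction of the mean displacement of a piece. By Proposition 5, that direction is $\hat v$.

For any $u$ with $u\cdot\hat v>0$,
$$\mathbb P\Big(\inf_tX_t\cdot u\le-L\Big)\le\sum_{k\ge0}\mathbb P\big(X_{\tau_k}\cdot u-|u|\,W_{k+1}\le-L\big).\tag{9}$$
After the first, the increments of $X_{\tau_k}\cdot u$ are i.i.d. with positive mean and all moments finite. By Rosenthal's inequality, (9) decays faster than every power of $L$. Since $\hat v\in\mathcal C$, Lemma 14 now applies to each $u=e_1\pm\delta_0e_i$, $2\le i\le d$.

There is $c_1>0$ such that $|x|\ge R$ and $|h(x)|\le c_1R$ imply $x\cdot u<-c_1R$ for one of these vectors $u$. It follows that $\mathbb P(W_1\ge R)\le Ce^{-cR}$. Chernoff's bound then shows that the $k$th term of (9) is at most $Ce^{-c(L+k)}$, for every fixed $u$ with $u\cdot\hat v>0$. Summing over $k$ completes the proof. ∎

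## 7. Proofs of the corollaries

**Verification of (X).** Suppose $\nu$ is uniformly elliptic and $R$ is large. Then $\nu(A)>0$ implies $\nu(A^R)=1$, so (X) holds.

For a Dirichlet law, use the coordinates $y_e=\log(\omega(e)/\omega(e_1))$, $e\ne e_1$. Their density is proportional to $e^{-\Phi}$, where
$$\Phi(y)=\Big(\sum_e\alpha_e\Big)\log\Big(1+\sum_{e\ne e_1}\exp y_e\Big)-\sum_{e\ne e_1}\alpha_ey_e.$$
This function is convex, and $\Phi(y)-\Phi(0)\ge c|y|$ for large $|y|$. Fix $r$ large. On $\{|y|>2r\}$, the map $y\mapsto y-ry/|y|$ is injective, has Jacobian at least $2^{-2d}$, and decreases $\Phi$ by at least $cr$. It therefore at least doubles the measure of every subset of $\{|y|>2r\}$.

If instead a set meets $\{|y|\le2r\}$, its neighbourhood of a sufficiently large fixed radius has measure at least $1/2$. A bounded change of $y$ changes the row entries by bounded factors, so (X) follows.

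**Proof of Corollary 3.** Theorem 1 gives (T). Under (T) and uniform ellipticity, the regeneration times have all moments, the velocity is nonzero, and the annealed invariance principle holds with nondegenerate covariance [S1]. These properties imply the quenched invariance principle [BZ, RS]. ∎

**Proof of Corollary 4.** If $\sum_e\alpha_ee=0$, then $X$ and $-X$ have the same law. Since (T) implies almost sure directional transience, it fails.

Otherwise $\alpha_e>\alpha_{-e}$ for some $e$, and $\mathbb P(A_e)>0$ by [ST, Theorem 1]. Theorem 1 gives (T). Under this condition, [BRS, Theorems 1–3] give finite regeneration moments of every order below $\kappa$, nonzero velocity for $\kappa>1$, and the annealed invariance principle for $\kappa>2$. Condition (T) and a regeneration moment of order above two give the quenched invariance principle [BSS]. For $\kappa\le1$ the velocity is zero [T]. ∎

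**What remains open.** Condition (X) enters only through Lemma 11. We do not know whether Theorem 1 holds for every elliptic law, or for the strongly mixing environments of [G].

## References

[BDR] N. Berger, A. Drewitz, A. F. Ramírez, Effective polynomial ballisticity conditions for random walk in random environment, *Comm. Pure Appl. Math.* 67 (2014).

[BRS] É. Bouchet, A. F. Ramírez, C. Sabot, Sharp ellipticity conditions for ballistic behavior of random walks in random environment, *Bernoulli* 22 (2016).

[BSS] É. Bouchet, C. Sabot, R. S. dos Santos, A quenched functional central limit theorem for random walks in random environments under $(T)_\gamma$, arXiv:1409.5528.

[BZ] N. Berger, O. Zeitouni, A quenched invariance principle for certain ballistic random walks in i.i.d. environments, arXiv:math/0702306.

[CR] D. Campos, A. F. Ramírez, Ellipticity criteria for ballistic behavior of random walks in random environment, arXiv:1212.4020.

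[G] X. Guo, *Diffusivity and ballistic behavior of random walk in random environment*, Ph.D. thesis, arXiv:1210.1723.

[GR] E. Guerra, A. F. Ramírez, A proof of Sznitman's conjecture about ballistic RWRE, *Comm. Pure Appl. Math.* 73 (2020).

[Gu] E. Guerra, On the connection between transient and ballistic behaviours for RWRE, arXiv:2006.00570.

[O1] OpenAI, A directional zero–one law under strict ellipticity, preprint (2026), github.com/openai/math.

[O2] OpenAI, Directional transience implies ballisticity, preprint (2026), github.com/openai/math.

[RS] F. Rassoul-Agha, T. Seppäläinen, Almost sure functional central limit theorem for ballistic random walk in random environment, arXiv:0705.4116.

[S1] A.-S. Sznitman, On a class of transient random walks in random environment, *Ann. Probab.* 29 (2001).

[S2] A.-S. Sznitman, An effective criterion for ballistic behavior of random walks in random environment, *Probab. Theory Related Fields* 122 (2002).

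[Sa] C. Sabot, Random Dirichlet environment viewed from the particle in dimension $d\ge3$, arXiv:1007.2565.

[ST] C. Sabot, L. Tournier, Reversed Dirichlet environment and directional transience of random walks in Dirichlet random environment, arXiv:0905.3917.

[SZ] A.-S. Sznitman, M. Zerner, A law of large numbers for random walks in random environment, *Ann. Probab.* 27 (1999).

[T] L. Tournier, Integrability of exit times and ballisticity for random walks in Dirichlet environment, arXiv:0801.2875.

[ZM] M. Zerner, F. Merkl, A zero-one law for planar random walks in random environment, *Ann. Probab.* 29 (2001).
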